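# Singular sets of box dimension greater than one for the Navier–Stokes equations with continuous viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has long been asked whether the interior singular set of a suitable weak solution to the 3D Navier–Stokes equations has parabolic box dimension at most one. We show that this bound fails after an arbitrarily small continuous change of the scalar viscosity. From analytic initial data, and with no external force, we construct a suitable weak solution whose singular set has Hausdorff dimension zero and upper box dimension at least $17/16$. The case of exactly constant viscosity remains open.

## 1. Introduction

This paper concerns the incompressible Navier–Stokes equations
$$
u_t+\operatorname{div}(u\otimes u)+\nabla p=\operatorname{div}(\mu E(u)),\qquad \operatorname{div}u=0,\qquad E(u)=\nabla u+\nabla u^{T},\tag{1.1}
$$
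on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with scalar viscosity $\mu(x,t)>0$. A point is singular if $u$ is unbounded in each of its neighborhoods. The set of singular points is denoted by $\mathcal S$. All dimensions refer to the parabolic metric.

For $\mu\equiv1$, Caffarelli, Kohn and Nirenberg [2] proved that $\dim_H\mathcal S\le1$ for suitable weak solutions. A series of papers has pursued the same bound for the upper box dimension. Robinson and Sadowski [18] obtained $\dim_B\mathcal S\le5/3$. This was lowered by Kukavica [8] ($135/82$), Kukavica and Pei [9] ($45/29$), Koh and Yang [7] ($95/63$), Wang and Wu [21] ($360/277$), Ren, Wang and Wu [17] ($975/758$), He, Wang and Zhou [5] ($2400/1903$), and Wang and Yang [22] ($7/6$). Recently Lu, Chi and Ren reached $15/13$ in the interior [12] and the bound $1$ at the boundary [13].

In the opposite direction, Scheffer [19] found singular sets of dimension close to one for the Navier–Stokes inequality, in which the momentum equation is discarded. OpenAI [15] constructed a point singularity for $\mu\equiv1$ with a smooth force; see Lei and Ren [11] for a simplified proof. Neither result gives a dimension above one. We exceed that value for (1.1), with $\mu$ continuous and uniformly close to $1$.

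Section 2 states the results and Section 3 fixes notation. Section 4 turns certain approximate solutions into exact ones. Section 5 constructs two building blocks, and Section 6 assembles them.

## 2. Main results

**Theorem 2.1.** *For every $\varepsilon>0$ there are a continuous function $\mu$ on $\mathbb T^3\times[0,\infty)$ with $|\mu-1|\le\varepsilon$, a constant $\Lambda$, and a suitable weak solution of (1.1) with initial velocity $\Lambda(\cos x_1+\cos x_2)e_3$, such that $\mathcal S$ is a compact subset of $\mathbb T^3\times(0,\infty)$ and*
$$
\dim_H\mathcal S=0,\qquad \dim_B\mathcal S\ge\frac{17}{16}.
$$
*The packing dimension of $\mathcal S$ is also at least $17/16$. Moreover, $\mu=1$ on $\mathcal S$, and $u,\nabla u$ are continuous off $\mathcal S$.*

**Remark 2.1.** The theorem does not settle the case $\mu\equiv1$. It shows that no argument stable under small continuous changes of the viscosity can prove $\dim_B\mathcal S\le1$. The class (1.1) retains scaling, Galilean invariance, the balance of linear and angular momentum, and the local energy inequality. Under rescaling about any point of $\mathcal S$, our viscosity converges locally uniformly to $1$.

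Write $x=(y,z)\in\mathbb R^2\times\mathbb R$. A *$C^1$ solution* is a distributional solution $(u,p,\mu)$ of (1.1) with $u,\nabla u,p,\mu$ continuous. A *cell of type $(w,\Gamma)$* is a region
$$
|y-y_0|<w,\qquad |z-z_0(t)|<\Gamma w,\qquad |t-t_0|<w^2,
$$
with $z_0$ smooth, in which $\mu=1$ and $u$ is the moving Poiseuille flow
$$
u=\big(z_0'(t)-\Gamma w^{-3}|y-y_0|^2\big)e_3 .
$$
We call $z_0'$ the *drift*. The number $\Gamma$ is the Reynolds number of the cell. Theorem 2.1 follows by iterating the next statement.

**Proposition 2.2.** *Let $\varepsilon,\eta>0$, and write $X\sim\lambda^a$ for $\lambda^{a+\eta}\le X\le\lambda^{a-\eta}$. For every sufficiently small $\lambda>0$ there is $\Gamma_0$ with the following property. If a $C^1$ solution has a cell of type $(w,\Gamma)$ with $\Gamma\ge\Gamma_0$, it can be changed on a compact subset of the cell into another $C^1$ solution, with $|\mu-1|\le\varepsilon$ there, in either of two ways.*

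**(B)** *The old cell contains $N\sim\lambda^{-7}$ cells with disjoint closures, of types satisfying $w'/w\sim\lambda$ and $\Gamma'/\Gamma\sim\lambda^2$. Their axes lie at distance between $w/4$ and $w/2$ from the old axis. Each new drift minus the old drift lies in $[-\Gamma/w,-\Gamma/(20w)]$.*

**(C)** *The old cell contains a cell with the same drift, $w'/w\sim\lambda$ and $\Gamma'/\Gamma\sim\lambda^{-1/3}$.*

The energy of a cell in its own frame is of order $\Gamma^3w$. Thus branching (B) and concentration (C) each lose only a small power of $\lambda$. We use (C) to create a small fast jet, and then fill the jet with singular points. The jet carries them so quickly that points which are close in the moving frame lie in different stationary cylinders.

Several ideas are borrowed. The slender scaling, the five radial moments, and the realization of a shear stress by pulses separated in time come from [15, 11]. The pulses there grow by centrifugal instability. Ours use the transient growth found by Orr [16] and Landahl [10]. The iteration in Lemma 4.2 follows Nash [14]; compare [3]. Vasseur [20] used moving frames in local regularity theory.

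## 3. Notations and definitions

**Definition 3.1.** A distributional solution of (1.1) is a *suitable weak solution* if, on bounded time intervals, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $p\in L^{3/2}$, and in distributions
$$
\partial_t\tfrac{|u|^2}2+\operatorname{div}\Big(\big(\tfrac{|u|^2}2+p\big)u-\mu E(u)u\Big)+\tfrac\mu2|E(u)|^2\le0 .
$$

For $\mu\equiv1$ this is the usual definition. If $N(S,r)$ is the least number of parabolic balls of radius $r$ covering $S$, then $\dim_BS=\limsup_{r\to0}\log N(S,r)/\log(1/r)$.

**Definition 3.2.** A smooth triple $(u,p,F)$, with $F$ a symmetric matrix field, is *$\delta$-admissible* if
$$
u_t+\operatorname{div}(u\otimes u)+\nabla p=\operatorname{div}(E(u)+F),\qquad\operatorname{div}u=0,\tag{3.1}
$$
$|F|\le\delta|E(u)|$ everywhere, and $F=o(|E(u)|)$ at each zero of $E(u)$.

Fix a small $\delta>0$ and put $\nu=1-\delta$. Scaling and passing to the frame of $z_0(t)$ reduce any cell to $w=1$, $u=-\Gamma r^2e_3$, where $r=|y|$. In the variable $Z=z/\Gamma$ it becomes
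$$
\mathcal C=\{r<1,\ |Z|<1,\ |t|<1\}.
$$

A *profile* consists of smooth fields $U=ve_\theta+We_3$, $V\perp e_3$ and $\sigma$, depending on $(y,Z,t)$, with $\operatorname{div}_yV+\partial_ZW=0$. It is of one of two kinds.

*Parallel:* $v=0$, the shear is $s=\nabla_yW$, $\sigma\perp e_3$, all fields respect the reflections in both coordinate axes of the $y$-plane, and
$$
\partial_tW+\operatorname{div}_y(VW)+\partial_Z(W^2)-4=\operatorname{div}_y\sigma.\tag{3.2}
$$

*Swirling:* all fields are axisymmetric, $V=V_re_r$, $\sigma=\sigma_\theta e_\theta+\sigma_ze_3$, and
$$
\begin{aligned}
\partial_tW+r^{-1}\partial_r(rV_rW)+\partial_Z(W^2+Q)-4&=r^{-1}\partial_r(r\sigma_z),\\
\partial_tv+r^{-2}\partial_r(r^2V_rv)+\partial_Z(Wv)&=r^{-2}\partial_r(r^2\sigma_\theta).
\end{aligned}\tag{3.3}
$$
Here $Q=-\int_r^\infty v^2\,dr/r$. The shear is $s=r\Omega_re_\theta+W_re_3$, where $\Omega=v/r$.

In both cases we require $W=-r^2$, $v=0$, $V=0$ and $\sigma=s$ outside a compact subset of $\mathcal C$. The associated velocity is $u_0=V+\Gamma U$.

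Put $\mathbf n=e_3$ in the parallel case and $\mathbf n=e_r$ in the swirling case. We write
$$
[\sigma]=\sigma\otimes\mathbf n+\mathbf n\otimes\sigma,\qquad R^\sharp=R\mathbf n-(\mathbf n\cdot R\mathbf n)\mathbf n .
$$
Then $[\sigma]^\sharp=\sigma$, $|[\sigma]|=\sqrt2|\sigma|$, and $E(u_0)=\Gamma[s]+O(1)$. The moments of a swirling profile are
$$
\begin{gathered}
M_1=\int(W+r^2)r\,dr,\qquad M_2=\int vr^2dr,\qquad M_3=\int\big(W^2-r^4-\tfrac12v^2\big)r\,dr,\\
M_4=\int Wvr^2dr,\qquad M_5=\int v^2\,\frac{dr}r .
\end{gathered}
$$
We also fix $W_*\in C_c^\infty(5/8,3/4)$ with $\int W_*r\,dr=0\ne\int W_*r^3dr$.

Our profiles contain finitely many compact *patches*, near which $\sigma=s$, $V=0$ and $v=0$. These will hold the new cells. Let $\mathcal P$ be the union of the patches and $\{s=0\}$. In our examples $\mathcal P\subset\{r\le1/2\}$, and each slice of $\mathcal P$ at fixed $(Z,t)$ has connected complement in the unit disc. In the swirling case the slice is a centered disc or the origin. We assume these properties throughout.

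**Definition 3.3.** A profile is a *$\delta$-profile* if the following hold.

1. $(\sigma-\nu s)\cdot s>0$ wherever $s\ne0$, and the closure $K$ of $\{|\sigma-s|>\delta|s|/2\}$ misses $\mathcal P$.
2. For large $\Gamma$, $u_0$ solves (3.1) with some pressure $p_0$ and $F_0=\Gamma[\sigma-s]+G$. Here $G=O(1)$ vanishes near the patches, and $G$ and $p_0+4\Gamma z$ have compact support in $\mathcal C$. This triple is $\delta$-admissible on a neighborhood of $\{s=0\}$ independent of $\Gamma$.
3. In the parallel case, $K$ misses $\{y_1y_2=0\}$ and $\int WW_*\,dy\neq0$. In the swirling case,
$$
s\cdot(s+2\Omega e_\theta)>0\quad\text{for }r>0,\tag{3.4}
$$
and, for $(Z,t)$ in the projection of $K$, the differential of $(M_1,\dots,M_5)$ is invertible on a fixed five-dimensional space of perturbations supported in $3/4<r<7/8$.

## 4. Auxiliary lemmas

We use the following results [1, 6]. Let $D$ be a bounded connected open set, and let $f$ be smooth with support in a fixed compact subset of $D$. If $f$ is scalar with integral zero, it is the divergence of a smooth vector field compactly supported in $D$. If $f$ is a vector field orthogonal to all infinitesimal rigid motions, it is the divergence of a smooth symmetric tensor compactly supported in $D$. The solution operators are linear and bounded in every $C^k$, $k\ge0$. The case of general $D$ follows from that of a ball by using chains of balls.

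**Lemma 4.1.** *Let $f=(f_y,f_z)$ be smooth and supported in a fixed compact subset of $\mathcal C\setminus\mathcal P$. Suppose that $f_z$, $yf_z$, $f_y$ and $y^\perp\cdot f_y$ have zero $y$-integral for every $(Z,t)$. Then, for $\Gamma\ge1$, $f=\operatorname{div}_xF$ with $F$ symmetric, supported in a fixed compact subset of $\mathcal C\setminus\mathcal P$, and $|F|\lesssim\|f\|_\infty+\|\partial_Zf\|_\infty$.*

*Proof.* After a partition of unity in $(Z,t)$, we work in a fixed connected planar domain avoiding $\mathcal P$. Solve $\operatorname{div}_yh=f_z$. Then $\int h=0$, and adding a compactly supported divergence-free field gives $\int y^\perp\cdot h=0$. Solve $\operatorname{div}_yF'=f_y-\Gamma^{-1}\partial_Zh$ and take $F=F'+h\otimes e_3+e_3\otimes h$. ∎

**Lemma 4.2.** *Let $\delta$ be sufficiently small, and let $(u,p,F)$ be $\delta$-admissible with $F$ compactly supported. There is a $C^1$ solution, equal to $(u,p,1)$ off $\operatorname{supp}F$, with $|\mu-1|\le C\delta^{1/2}$ for an absolute constant $C$.*

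*Proof.* **Step 1)** For a unit vector $n$ and a traceless symmetric matrix $E$, put $e_n=En-(n\cdot En)n$ and $P_nE=e_n\otimes n+n\otimes e_n$. If a traceless symmetric $X$ is orthogonal to every $P_nE$, then
$$
|n|^2\,Xn\cdot En=(n\cdot Xn)(n\cdot En)\qquad(n\in\mathbb R^3).
$$
The polynomial $|n|^2$ is irreducible and divides no nonzero traceless quadratic form. Hence, for $E\neq0$, the matrices $P_nE$ span all traceless symmetric matrices.

The spherical average of $P_n$ is a multiple of the identity, and it lies in the relative interior of the convex hull of the $P_n$. We can therefore choose finitely many $P_j=P_{n_j}$ with the same linear span, such that a strictly positive combination of them is a multiple of the identity. Every traceless symmetric $F$ with $|F|\le\vartheta|E|$ then has a decomposition
$$
F=c_0E+\sum_jc_j(E-P_jE),\qquad |c_0|\le C\vartheta,\quad0<c_j\le C\vartheta,\tag{4.1}
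$$
with coefficients smooth in $(E,F)$ for $E\ne0$.

**Step 2)** Suppose (3.1) holds with stress $\mu E+F$, where $E=E(u)$. For a small $b\in C_c^\infty$ and large $N$, set
$$
u'=u+\operatorname{curl}\operatorname{curl}\big(N^{-3}b\,e_n\sin(Nn\cdot x)\big),\qquad \mu'=\frac{\mu}{1+b\cos(Nn\cdot x)} .
$$
If the support winds around the $z$-circle, take $Nn_3\in\mathbb Z$. Then
$$
\mu'E(u')=\mu P_nE+\mu'(E-P_nE)+O(N^{-1}).
$$
Write $\mu'=\mu(1-b^2)^{-1/2}+h$, where $h$ has mean zero in the fast phase, and let $H$ be its mean-zero second primitive in that phase. The matrix $A_0=E-P_nE-(n\cdot En)I$ annihilates $n$. For $A=N^{-2}HA_0$, the symmetric tensor
$$
\Delta A-E(\operatorname{div}A)+(\operatorname{div}\operatorname{div}A)I
$$
is divergence free and equals $hA_0+O(N^{-1})$. The term $h(n\cdot En)I$ goes into the pressure. Since $\operatorname{curl}\operatorname{curl}\Psi=\operatorname{div}(2(\operatorname{div}\Psi)I-E(\Psi))$, the change in the inertial terms is the divergence of a symmetric $O(N^{-1})$ tensor. The new error is thus
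$$
F'=F-\mu\big((1-b^2)^{-1/2}-1\big)(E-P_nE)+O(N^{-1}).
$$

**Step 3)** We always move the trace of $F$ into $p$. Let $\mathcal O$ be the open set where the initial $F$ is nonzero. Suppose that $|F|\le\vartheta|E|$ and that $|F|/|E|\to0$ at $\partial\mathcal O$. Choose a cutoff $\psi\in C_c^\infty(\mathcal O)$ equal to $1$ at the points of $\mathcal O$ where $|F|\ge\vartheta|E|/4$. Add $\psi^2c_0$ to $\mu$. Then apply Step 2 successively with $n=n_j$ and $b=\psi(2c_j/\mu)^{1/2}$, these amplitudes being fixed at the start.

For large frequencies, $\mu$ changes by $O(\vartheta^{1/2})$, while $\nabla u$ and $p$ change by $O(\vartheta^{1/2})|E|$. By (4.1) the new error is $(1-\psi^2)F+O(\vartheta^{3/2})|E|$. The hypothesis therefore holds again with $\vartheta/2$. Iterating from $\vartheta=\delta$ gives uniform convergence of $u,\nabla u,p,\mu$, and $F\to0$. ∎

Next, freeze $s\neq0$ and $\Omega$ at one point, and let $\nu'\in[1/2,1]$. A *pulse* consists of a compactly supported amplitude $a(\tau)$, a scalar $\pi(\tau)$ and a wave vector $k(\tau)\ne0$ with $a\cdot k=0$. Its error is
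$$
f=a'+Ba+\nu'|k|^2a+\pi k .
$$
In the parallel case $k\perp e_3$ is constant and $Ba=(a\cdot s)e_3$. In the swirling case we use cylindrical components, and
$$
k=\kappa\big(\hat k-(\hat k\cdot s)(\tau-\tau_0)e_r\big),\qquad Ba=-2\Omega a_\theta e_r+a_r(s+2\Omega e_\theta),
$$
with constants $\kappa,\tau_0$ and a unit vector $\hat k\perp e_r$.

**Lemma 4.3.** *Let $\sigma_*\cdot s>0$ and $\epsilon>0$. In the swirling case assume (3.4). There are one or two pulses such that, for all large $T$, finitely many translates with disjoint supports in $(0,T)$ satisfy*
$$
|f|\le\epsilon|k|,\qquad\Big|\frac1{2T}\int\sum(a\otimes a)^\sharp d\tau+\sigma_*\Big|\le\epsilon,
$$
$$
\big|[s]+c(a\otimes k+k\otimes a)\big|\ge\sqrt2\,s_0-\epsilon\qquad(|c|\le1).
$$
*In the swirling case $s_0=\frac{\sqrt3}2|s|$. In the parallel case $s_0=s\cdot\sigma_*/|\sigma_*|$, and also $|a_y|^2\le\epsilon$.*

*Proof.* **Step 1)** In the parallel case put $d=\sigma_*/|\sigma_*|$ and take $k\perp d$ with $\nu'|k|^2=1/T_1$. Choose $b_0\in C_c^\infty(0,1)$ with $\int b_0^2=2\sigma_*\cdot s$, and set
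$$
b=T_1^{1/2}b_0(\tau/T_1),\qquad a=be_3-\frac{b'+b/T_1}{d\cdot s}\,d,\qquad\pi=0.
$$
Then $f_3=0$, $|f|/|k|+|a_y|^2=O(T_1^{-1})$, and $(2T_1)^{-1}\int(a\otimes a)^\sharp=-\sigma_*$. Also $a\otimes k+k\otimes a=[bk]+O(T_1^{-1})$, and $\operatorname{dist}(s,\mathbb Rk)=s_0$. Take $T_1$ large and fill $(0,T)$ with translates.

**Step 2)** In the swirling case take $\hat k$ close to the direction of $s+2\Omega e_\theta$. Let $l$ be its rotation by a right angle in the plane $e_r^\perp$, and put
$$
\alpha=\hat k\cdot s>0,\qquad\beta=l\cdot(s+2\Omega e_\theta),\qquad\alpha^2\gamma(\gamma+1)=-2\Omega l_\theta\beta .
$$
Here $\beta\ne0$ is small and may have either sign, and $\gamma=O(\beta)$ is the small root. Take $\tau_0=0$. If
$$
\big((1+\alpha^2\tau^2)\xi'\big)'=\alpha^2\gamma(\gamma+1)\xi,
$$
then substitution shows that $a^0=\xi'(e_r+\alpha\tau\hat k)-\beta\xi l$ is orthogonal to $k$, and that $(a^0)'+Ba^0$ is parallel to $k$.

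Infinity is a regular singular point of this equation, with behaviors $|\tau|^\gamma$ and $|\tau|^{-1-\gamma}$. A nonzero solution cannot have the second behavior at both ends. Otherwise integration by parts would contradict Hardy's inequality $\int\tau^2(\xi')^2\ge\frac14\int\xi^2$. We may therefore arrange that
$$
a^0=O(|\tau|^{-1-\gamma})\ \ (\tau\to-\infty),\qquad a^0=-\tau^\gamma(m+o(1))\ \ (\tau\to+\infty),\qquad m=\beta l-\gamma\alpha\hat k,
$$
with $\xi/\tau^\gamma\to1$ at $+\infty$.

The definition of $\gamma$ gives $m\cdot s=|m|^2>0$. As $\beta\to0$, the vector $m/\beta$ tends to a nonzero vector perpendicular to $s$. The two signs of $\beta$ thus give vectors $m_\pm$ with $\operatorname{dist}(s,\mathbb Rm_\pm)\ge s_0$ and $\sigma_*=c_+m_++c_-m_-$, where $c_\pm>0$.

**Step 3)** Take $\nu'\kappa^2=T_1^{-3}$. Let $\chi$ equal $1$ on $[-1,L]$, with support in $(-2,L+1)$ and $|\chi'|\le2$. Set
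$$
a=AT_1^{1/2-\gamma}h\,a^0,\qquad h=\chi(\tau/T_1)\exp\Big(-\nu'\int_0^\tau|k|^2\Big).
$$
With the appropriate $\pi$, only $\chi'$ contributes to $f$. Hence $|f|/|k|\lesssim A(T_1^{-1-2\gamma}+e^{-cL^3})$. Moreover,
$$
(a^0\otimes a^0)^\sharp\cdot l=-\tfrac\beta2(\xi^2)',\qquad(a^0\otimes a^0)^\sharp\cdot s=-\tfrac12(|a^0|^2)'.
$$
The vectors $l$ and $s$ are independent. Integrating by parts gives, as $T_1\to\infty$,
$$
\frac1{T_1}\int(a\otimes a)^\sharp\to-\frac{A^2I_L}2\,m,\qquad I_L=-\int_0^\infty x^{2\gamma}\big(\chi^2e^{-2\alpha^2x^3/3}\big)'dx .
$$
Since $I_L$ has a positive limit as $L\to\infty$, a choice $A=O(\sqrt L)$ makes the mean of $\frac12(a\otimes a)^\sharp$ over the pulse tend to $-2c_\pm m_\pm$.

Finally, $|a||k|\lesssim A((1+|\tau|)/T_1)^{1+\gamma}$, and $|a||k|\to0$ uniformly for $\tau\le0$. For $\tau\ge cT_1$, the directions of $a$ and $k$ tend to those of $-m$ and $-e_r$. So the distance from $a\otimes k+k\otimes a$ to $\mathbb R[m]$ tends to zero uniformly. Choose $L$, then $T_1$, large. Fill each half of $(0,T)$ with translates of one of the two pulses. ∎

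**Lemma 4.4.** *Given a $\delta$-profile, for all large $\Gamma$ there is a $2\delta$-admissible triple which equals $(u_0,p_0,0)$ near the patches and outside a compact subset of $\mathcal C$.*

*Proof.* We choose a small $\epsilon$, then the pulses, then a large number $n$, and finally $\Gamma$.

**Step 1) The waves.** Take a cutoff $\psi$, with the symmetries of the profile, equal to $1$ near $K$ and supported in a small neighborhood of $K$. At each point of $\operatorname{supp}\psi$ apply Lemma 4.3 with $\sigma_*=16(\sigma-\nu s)$ and $\nu'=1-\delta\psi^2$. On a small neighborhood of that point, freezing the coefficients causes errors at most $\epsilon$ in all the quantities below. Finitely many such neighborhoods cover $\operatorname{supp}\psi$, so one $T$ serves for all.

Take a partition $\sum\chi_j^2=1$ subordinate to a fine grid of overlapping cubes. Color the cubes with $0,\dots,15$ so that cubes of equal color are disjoint. In the swirling case the cubes are in $(r,Z,t)$. In the parallel case we work in one quadrant and reflect. Introduce the clock
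$$
\tau=\Gamma t-nr .
$$
A cube of color $i$ runs its pulses when $\tau\in(iT,(i+1)T)$ modulo $16T$. Different pulses then have disjoint supports.

In the parallel case the phase of a pulse is $\varphi=k\cdot y$. In the swirling case it is
$$
\varphi=m_0\theta+k_zz-(\Gamma t-\tau_0)\varpi+n\int_{r_j}^r r'\partial_r\varpi\,dr',\qquad\varpi=m_0\Omega+k_zW.
$$
Here $r_j$ is the frozen radius, and $m_0=r_jk_\theta+O(\Gamma^{-1/2})$ is chosen with $\Gamma^{1/2}m_0\in\mathbb Z$. Note that $\partial_r\varphi=-(\tau-\tau_0)\partial_r\varpi$. In both cases $\nabla\varphi$ is close to $k(\tau)$, together with its $\tau$-derivative, and $(\partial_t+u_0\cdot\nabla)\varphi=O(1)$ on the pulse. Summing over all pulses, define
$$
u^w=\sum\operatorname{curl}\operatorname{curl}\Big(\Gamma^{-1/2}\psi\chi_j\frac{a(\tau)}{|\nabla\varphi|^2}\cos(\Gamma^{1/2}\varphi)\Big),\qquad p^w=\Gamma\sum\psi\chi_j\pi\sin(\Gamma^{1/2}\varphi).
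$$
The tensor $R=\frac12\psi^2\sum\chi_j^2a\otimes a$ is periodic in $\tau$. Its mean satisfies
$$
\langle R\rangle^\sharp=-\sigma^e+O(\epsilon),\qquad \sigma^e=\psi^2(\sigma-\nu s).
$$

**Step 2) The oscillating error.** Let $\bar u=u_0+u'$, where the corrector $u'$ of Step 3 is $O(1)$ together with its spatial derivatives. For one pulse consider
$$
\partial_tu^w+\operatorname{div}(\bar u\otimes u^w+u^w\otimes\bar u+u^w\otimes u^w-\Gamma R)+\nabla p^w-\nu'\Delta u^w.\tag{4.2}
$$
Expand it in harmonics of $\Gamma^{1/2}\varphi$. The zeroth harmonic is the divergence of a symmetric tensor of size $O(\epsilon\Gamma)+o(\Gamma)$. The first has amplitude $O(\epsilon\Gamma^{3/2}|k|)+O(\Gamma)$, by Lemma 4.3. The second has amplitude $O(\Gamma)$, because the leading amplitude of $u^w$ is orthogonal to $\nabla\varphi$.

For a vector $h$, the symmetric matrix
$$
|k|^{-2}(h\otimes k+k\otimes h)-|k|^{-4}(h\cdot k)k\otimes k
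$$
maps $k$ to $h$. Use this repeatedly with $k=\nabla\varphi$. It writes the nonzero harmonics as the divergence of an $O(\epsilon\Gamma)+o(\Gamma)$ tensor, up to a remainder of arbitrarily high order in $\Gamma^{-1}$.

Expression (4.2) is itself the divergence of a compactly supported symmetric tensor. So the remainder is orthogonal to rigid motions. We invert it on a slightly larger cube, rotated about the axis in the swirling case. Rescaling $z$ costs only a fixed power of $\Gamma$. Thus (4.2) equals $\operatorname{div}F^w$ with $|F^w|\le C\epsilon\Gamma$ for large $\Gamma$.

**Step 3) The mean error.** Put $R^*=R-[\langle R\rangle^\sharp]$, and in the parallel case also delete the $y$–$y$ block. Then $R=R^*-[\sigma^e]+O(\epsilon)$. Let $H$ be the mean-zero $\tau$-primitive of $(R^*)^\sharp$. Set
$$
U'=v'e_\theta+W'e_3=-\operatorname{div}_y[H]+\bar U',\qquad\Theta=U\otimes U'+U'\otimes U+R^*+qI .
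$$
The $y$-derivatives also act on the clock. The field $\bar U'$ is independent of $\tau$ and will be chosen below. In the parallel case $q=0$. In the swirling case $q$ vanishes for large $r$ and solves
$$
\partial_r(q+R_{rr})=(R_{\theta\theta}-R_{rr}+2vv')/r .
$$
In both cases
$$
\partial_\tau U'+\operatorname{div}_y\Theta=0.\tag{4.3}
$$
We want $\int W'dy=\int rv'dy=0$ and
$$
q=0\text{ near }\mathcal P,\qquad\int\Theta_{33}\,dy=0,\qquad\int y^\perp\cdot\Theta e_3\,dy=0.\tag{4.4}
$$

In the swirling case, the $\tau$-means of these five conditions prescribe the differential of $(M_1,\dots,M_5)$ on $\bar U'$. They can be met by Definition 3.3(3). In the parallel case a multiple of $W_*e_3$ suffices, by symmetry. The oscillating parts of the three quantities in (4.4) are $O(1/n)$, by integration by parts in $r$. We remove them by changing $R^*_{\theta\theta}$, $R^*_{\theta z}$ and $R^*_{zz}$ by $O(1/n)$ in $5/8<r<7/8$, adjusting $q$ accordingly. Only $R^*_{zz}$ is changed in the parallel case.

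Write $W'=\operatorname{div}_y\Phi$ with $\Phi$ supported away from $\mathcal P$. Then $u'=U'-\Gamma^{-1}\partial_Z\Phi$ is divergence free. By (4.3), the field $\partial_tu'+\Gamma\operatorname{div}_x\Theta$ and its $Z$-derivative are $O(1)$. By (4.4) and symmetry, Lemma 4.1 applies to it. Therefore
$$
\partial_tu'+\operatorname{div}(\bar u\otimes\bar u-u_0\otimes u_0+\Gamma R)+\Gamma\nabla q=\operatorname{div}(-\Gamma[\sigma^e]+F^m),
$$
where $F^m$ vanishes near $\mathcal P$. It is $O(\epsilon\Gamma)$ on $\operatorname{supp}\psi$, apart from an $O(\Gamma/n)$ term in the outer annulus and an $O(1)$ term.

**Step 4) Conclusion.** The fields $u=\bar u+u^w$ and $p=p_0+\Gamma q+p^w$ solve (3.1). Near $\mathcal P$ nothing has changed. Elsewhere
$$
F=\Gamma(1-\psi^2)[\sigma-s]-\delta\psi^2E(u)+F^{\rm err},
$$
where $F^{\rm err}$ consists of $G$ and errors of the kinds just estimated.

By Lemma 4.3, $|E(u)|\ge c\Gamma$ on $\operatorname{supp}\psi$, with $c$ independent of $\epsilon$. Off $K$, the angle between $\sigma-\nu s$ and $s$ is at most $30^\circ$, so $|E(u)|\ge\Gamma|s|$ there. The first two terms of $F$ are thus bounded by $(1+2^{-1/2})\delta|E(u)|$. Our order of choices makes the last term smaller than $\delta|E(u)|/4$ outside the neighborhood in Definition 3.3(2). ∎

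## 5. Proof of Proposition 2.2

Choose $\delta$ with $C(2\delta)^{1/2}\le\varepsilon$. By Lemmas 4.2 and 4.4, it is enough to construct $\delta$-profiles with suitable patches. If $W=c(t)-A|y-y_0|^2$ on a patch, a cell of width $w'$ inside it has
$$
\Gamma'/\Gamma=A(w')^3,\qquad\text{half-length }A(w')^4\text{ in }Z,\qquad\text{drift }\Gamma c(t).\tag{5.1}
$$
Constants may depend on $\delta$ and $\eta$. Those entering the sizes and number of the new cells will not depend on $\lambda$.

### 5.1. Branching

We first create and then remove a round extremum in a linear shear.

**Lemma 5.1.** *There are smooth $\omega(\xi,\tau,\zeta)\in\mathbb R$ and $\varsigma(\xi,\tau,\zeta)\in\mathbb R^2$, for $\xi\in\mathbb R^2$, $\tau\in\mathbb R$, $0\le\zeta\le1$, with the following properties.*

1. *$\partial_\tau\omega=\operatorname{div}\varsigma$. The differences $\omega-\xi_1$ and $\varsigma-e_1$ have compact support and vanish for small $\zeta$.*
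2. *$(\varsigma-\nu\nabla\omega)\cdot\nabla\omega>0$ wherever $\nabla\omega\ne0$.*
3. *Critical points lie on $\xi_2=0$. Near them $\partial_2\omega/\xi_2\ge1$, $\varsigma-\nabla\omega=O(\xi_2^2)$, and $\partial_\zeta\omega\neq0$.*
4. *For $\zeta=1$ and small $(\xi,\tau)$, we have $\omega=|\xi|^2+4\tau-1$ and $\varsigma=\nabla\omega$.*

*Proof.* Choose $d_1\in C_c^\infty(\mathbb R)$ with $d_1\ge0$, $d_1''\ge-2$, and $d_1=1+\xi_1-\xi_1^2$ near $0$. Put $d=d_1(\xi_1)d_2(\tau)d_3(\xi_2)$, where $d_2,d_3$ are slowly varying cutoffs equal to $1$ on $[-1,1]$, so that $|\partial_\tau d|\le1$. Let $\phi(0)=0$ and $\phi'(\xi_2)=\xi_2\chi(\xi_2/\epsilon)$, where $\chi$ is an even cutoff supported in $(-1,1)$ and equal to $1$ near $0$. For $0\le b\le1$ define
$$
k=4-b(\partial_\tau-\partial_1^2)d\ge1,\qquad H_b=\xi_1-bd+4\tau+\tfrac12\xi_2^2+(k-1)\phi,
$$
$$
\varsigma^H=\Big(\partial_1H_b,\ \int_0^{\xi_2}(\partial_\tau-\partial_1^2)H_b\,d\xi_2'\Big).
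$$
Then $\partial_\tau H_b=\operatorname{div}\varsigma^H$, and the integrand is $k+O(\phi)$.

For $|\xi_2|\le1$ we have $1\le\partial_2H_b/\xi_2\le k$ and $\varsigma^H_2/\xi_2=k+O(\epsilon^2)$. For $|\xi_2|\ge1$ we have $\partial_2H_b/\xi_2=1+O(\|d_3'\|_\infty+\epsilon^2)$ and $\varsigma_2^H/\xi_2\ge1-C\epsilon^2$. So $(H_b,\varsigma^H)$ satisfies (2) when $\|d_3'\|_\infty$ and $\epsilon$ are small. It also satisfies (3) and (4), with $b$ in place of $\zeta$. Here we use that $\partial_1d>0$, and hence $d>0$, at a critical point.

It remains to localize. Choose $R$ so that $D=\{|H_0-4\tau|\le R,\ |\xi_2|\le R\}$ contains the $\xi$-support of $d$ in its interior. Put
$$
\omega=\xi_1+a(\zeta)X(\xi,\tau)\big(H_{b(\zeta)}-\xi_1\big)-c(\tau,\zeta)Y(\xi).
$$
The function $a$ vanishes near $0$ and equals $1$ for $\zeta\ge1/3$. The function $b$ vanishes for $\zeta\le2/3$, has $b'>0$ afterwards, and has $b(1)=1$. The cutoff $X$ equals $1$ near $D\times\operatorname{supp}d_2$ and varies slowly in $\xi_1$. The bump $Y$ is wide, has integral one and misses $D$. The number $c$ makes $\int(\omega-\xi_1)d\xi=0$.

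Let $\omega_0$ be the same expression with $H_0$ in place of $H_b$, and the same $c$. Then $\omega_0=\omega$ off $\operatorname{supp}d$, and we may arrange $\partial_1\omega_0\ge1/2$.

The requirements on $\varsigma$ are convex and involve no $(\tau,\zeta)$-derivatives of it. So it suffices to construct $\varsigma$ locally in $(\tau,\zeta)$, taking $e_1$ for large $|\tau|$ or small $\zeta$. Choose a compactly supported perturbation $\varsigma^1$ of $e_1$ with divergence $\partial_\tau\omega$. Near parameters admitting critical points, choose it equal to $\varsigma^H$ near $D$. For the other parameters, read $D=\emptyset$ below and use $\omega$ in place of $\omega_0$. This is legitimate because, for small $\epsilon$, the choice $\varsigma^H$ is available whenever $\partial_1\omega$ fails to be positive. Set
$$
\varsigma=\varsigma^1+(\partial_2\Psi,-\partial_1\Psi),\qquad\Psi(\xi)=\int_0^{\xi_2}m(\omega_0(\xi),\xi_2')\,d\xi_2'.
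$$
Off $D$ this adds $m\,\partial_1\omega$ to $\varsigma\cdot\nabla\omega$.

In the coordinates $(\omega_0,\xi_2)$ the set $D$ is a rectangle. Choose $m$ zero on $D$, nonnegative on the supports of $\omega-\xi_1$ and $\varsigma^1-e_1$, and large on the compact set where (2) fails for $\varsigma^1$. Give $m$ long negative tails with $m\ge-\delta/2$, so that it has compact support and $\int_0^{\pm\infty}m\,d\xi_2=0$. Then $\Psi$ has compact support and vanishes on $D$, and (2) holds everywhere. ∎

*Proof of (B).* **Step 1)** Take centers $y_j$ on a lattice of spacing $L\lambda$ in a fixed disc, compactly contained in $\{y_1,y_2>0,\ 1/4<r<1/2\}$. Take times $t_i\in(-1/2,1/2)$ of spacing $L\lambda^2$. Let $\xi$ be $(y-y_j)/\lambda$, rotated so that $e_1$ points along $y_j$, and let $\tau=(t-t_i)/\lambda^2$. Choose $\zeta(Z)$ equal to $1$ for $|Z|\le1/4$ and to $0$ for $|Z|\ge1/2$, with $\zeta'\ne0$ in between. Set
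$$
W=-r^2-\sum_{i,j}2|y_j|\lambda(\omega-\xi_1)+a(Z,t)W_*(r),
$$
including the reflected terms in the other quadrants. For large $L$ the summands have disjoint supports.

Each summand has integral zero and changes $\int W^2dy$ by $O(\lambda^4)$. So we can choose $a$ with $\int(W^2-r^4)dy=0$ and
$$
|a|+|\partial_Za|\lesssim\lambda^2,\qquad|\partial_ta|\lesssim L^{-2}.
$$

**Step 2)** Around each center take a *core*: a disc of fixed radius in $\xi$ containing all critical points of $\omega$. There is an inverse divergence $\mathcal B$ on the annulus $1/8<r<7/8$, bounded in $L^\infty$ uniformly in $\lambda$, such that on each core $\mathcal Bf$ is obtained by integrating $f$ in the $\xi_2$-direction from $\xi_2=0$. Indeed, near a core the standard solution differs from this one by $\nabla^\perp\Psi$ with $\Psi=O(\lambda\|f\|_\infty)$, and we cut off $\Psi$. We make $\mathcal B$ respect the reflections.

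Let $\Phi_*$ be the compactly supported radial field with divergence $W_*$. Put $V=-\mathcal B\partial_ZW$ and
$$
\sigma=-2y-\sum_{i,j}2|y_j|(\varsigma-e_1)+\partial_ta\,\Phi_*+\mathcal B\big(V\cdot\nabla_yW+W\partial_ZW\big).
$$
The last argument is $O(\lambda)$ and has integral zero by the choice of $a$. Equation (3.2) holds.

Outside the inserted pieces, $\sigma-s=O(L^{-2}+\lambda)$, and it vanishes near $r=0$. Inside them $s=-2|y_j|\nabla\omega-2\lambda\xi$. Near the critical set of $\omega$,
$$
|s|\gtrsim|\xi_2|,\qquad|\sigma-s|\lesssim\xi_2^2+\lambda|\xi_2|.
$$
Fix $L$ large. For small $\lambda$, conditions (1) and (3) of Definition 3.3 follow from Lemma 5.1 and compactness.

**Step 3)** Take $p_0=-4\Gamma z+\partial_ZW$. The axial part of (3.1) then holds with stress $\Gamma[\sigma-s]$. The transverse part requires a symmetric planar tensor $G$ with
$$
\operatorname{div}_yG=f:=\partial_tV+\operatorname{div}_y(V\otimes V)+\partial_Z(WV-\sigma+s)-\Delta_yV-\Gamma^{-2}\partial_Z^2V+\nabla_y\partial_ZW.
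$$
By symmetry $f$ is orthogonal to rigid motions, so a compactly supported solution exists in the annulus. Near a core, another solution is obtained by setting $G_{11}=0$ and integrating for $G_{12}$, then $G_{22}$, from $\xi_2=0$. The two differ by $\nabla^\perp\nabla^\perp$ of a potential. Cutting off this potential gives $|G|\le C_\lambda\|f(\cdot,Z,t)\|_{C^1}|\xi_2|$ on the cores.

Also $|\partial_ZV|\le C_\lambda|\xi_2|$ there. Hence $|F_0|\le\delta|E(u_0)|$ near $\{s=0\}$ for large $\Gamma$. At a zero of $E(u_0)$ in a core we have $s=0$ and $\partial_ZW=0$. By Lemma 5.1(3), this forces $|Z|\le1/4$. On that interval $V$, $f$ and the last term of $\sigma$ vanish. So $F_0=o(|\xi_2|)$ at such a zero, and condition (2) holds.

**Step 4)** For $|Z|\le1/4$ and small $(\xi,\tau)$,
$$
W=c_{ij}(t)-(1+2|y_j|/\lambda)|y-y_j|^2,\qquad c_{ij}=-|y_j|^2+O(\lambda).
$$
Slightly smaller boxes give $\asymp\lambda^{-4}$ patches. By (5.1), each holds $\asymp\lambda^{-3}$ separated cells with $w'\asymp\lambda$ and $\Gamma'/\Gamma\asymp\lambda^2$. This proves (B). ∎

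### 5.2. Concentration

*Proof of (C).* Fix $g<1/3$ with $0<1/3-g<\eta/2$ and $g>0$.

**Step 1) Reduction.** Given $(W,v)$ with $M_1=\dots=M_4=0$, define $V$ and $\sigma$ by integrating incompressibility and (3.3) from the axis. Since $\int Qr\,dr=-\frac12\int v^2r\,dr$, this gives a profile. Multiplying (3.3) by $W$ and $v$ yields
$$
\int_0^1\sigma\cdot s\,r\,dr=1-\partial_te-\partial_ZJ,\tag{5.2}
$$
$$
e=\int\tfrac12(W^2+v^2)r\,dr,\qquad J=\int W\big(\tfrac12(W^2+v^2)+Q\big)r\,dr .
$$
We shall maintain
$$
W=\tfrac14\big(\partial_ZQ|_{r=0}-4\big)r^2\quad\text{near the axis},\tag{5.3}
$$
which gives $V_r=O(r^3)$ and $\sigma_z-W_r=O(r^3)$. We first obtain the positivity in Definition 3.3(1) after integration in $r$, and then make it pointwise.

**Step 2) A radial shape.** There are $\mathsf v$ and a smooth family $\mathsf W(\cdot\,;q)$, for small $q\in\mathbb R^2$, supported in $(1,2)$, with
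$$
\int\mathsf Wr=\int\mathsf vr^2=\int\mathsf W\mathsf vr^2=0,\qquad\int(\mathsf W^2-\tfrac12\mathsf v^2)r=q_1,\qquad J=q_2,\qquad\tfrac34\int\mathsf v^2r=1,
$$
and, for $\Omega=\mathsf v/r$,
$$
\mathsf W_r\le-|\Omega|\quad\text{wherever }\Omega\Omega_r\le0.\tag{5.4}
$$

To see this, take $\mathsf v=r^{-2}v_1((r-\frac32)/\epsilon)$, where $v_1\ne0$ is a test function of integral zero. There is an interval $I$, of length comparable to $\epsilon$, on which $\Omega\Omega_r>0$. Choose $W^0=O(\epsilon)$, supported in an interval of length $O(\epsilon)$, satisfying (5.4). No restriction is imposed on $I$. So we can also arrange the two linear conditions on $W^0$, and $W^0=0$ on a subinterval $I'\subset I$. For small $\epsilon$, the number $T_0=\int((W^0)^2-\frac12\mathsf v^2)r$ is negative.

Choose $w_1,w_2$ with disjoint supports in $I'$, of norm one in $L^2(r\,dr)$, and orthogonal to $1$, $r\mathsf v$ and $\frac12\mathsf v^2+Q$. Narrow spikes with small corrections make $c_1=\frac12\int w_1^3r$ large and positive, and $c_2=\frac12\int w_2^3r$ large and negative. For $\mathsf W=W^0+a_1w_1+a_2w_2$ we get
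$$
q_1=T_0+a_1^2+a_2^2,\qquad q_2=J_0+c_1a_1^3+c_2a_2^3,
$$
where $J_0$ does not depend on the $w_i$. Both vanish at some point with $a_1,a_2>0$. The Jacobian $6a_1a_2(c_2a_2-c_1a_1)$ is nonzero there. Apply the inverse function theorem, and multiply by a constant to normalize.

**Step 3) A concentrating vortex in fluid at rest.** Define $N(Z,t)$ by $Z^2N^{-2(1-g)}+t^2N^{-4}=1$. Put $\rho=\lambda h(N/\lambda)$, where $h$ is smooth, $h(x)=1$ for $x\le1/2$, $h(x)=x$ for $x\ge2$, and $0\le xh'/h\le1$. With a cutoff $\chi$ equal to $1$ near $0$, set
$$
\Psi=C_0Z\rho^{-2g}+\lambda^{-1-g}Z^2\chi(N/\lambda),
$$
$$
e_*=\partial_Z\Psi-2t\rho^{-2-2g},\qquad J_*=-\partial_t\Psi-(1-g)Z\rho^{-2-2g}.
$$
We have $(1-g)ZN_Z+2tN_t=N$, with both terms nonnegative. It follows that $\partial_Z(Z\rho^{-2g})\ge\frac{1-3g}{1-g}\rho^{-2g}$. For large $C_0$, therefore,
$$
e_*\asymp\rho^{-2g},\qquad|J_*|\lesssim\rho^{-1-3g},\qquad\partial_te_*+\partial_ZJ_*\le-(1-3g)\rho^{-2-2g}.\tag{5.5}
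$$
In these and the following upper bounds, a $t$-derivative costs $\rho^{-2}$ and a $Z$-derivative costs $\rho^{g-1}$.

Let $X(Z,t)$ be a cutoff equal to $1$ for $N\le1$ and supported in $N<2$. Put $R=L\rho$ and
$$
\hat v=\frac{XMe_*^{1/2}}R\,\mathsf v\Big(\frac rR\Big),\qquad
\hat W=\frac{XMe_*^{1/2}}R\,\mathsf W\Big(\frac rR;q\Big)+\frac{\partial_ZQ_0}4\,r^2\chi_0\Big(\frac r{\kappa\rho}\Big).
$$
Here $Q_0=-\int\hat v^2dr/r$. The function $\chi_0$ equals $1$ on $[0,1]$, is supported in $[0,2)$, and satisfies $\int\chi_0r^3dr=0$. We choose $L$ large, then $M$ large, then $\kappa$ small, all independently of $\lambda$.

Take $q_2=RJ_*/(Me_*^{3/2})=O(L/M)$. Choose $q_1=O(\kappa^6)$ so that $\int(\hat W^2-\frac12\hat v^2)r=0$. This $q_1$ is smooth, because $\partial_ZQ_0$ is $X$ times a smooth function. The pair $(\hat W,\hat v)$ then has
$$
\hat e=X^2M^2e_*,\qquad\hat J=X^3M^2J_*+O(\kappa^8\rho^{-1-3g}),
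$$
$$
\int|\hat s|^2r\,dr\le\big(CM^2L^{-2}+O(\kappa^4)\big)\rho^{-2-2g}.
$$
By (5.5), the quantity $\partial_t\hat e+\partial_Z\hat J+2\int|\hat s|^2r\,dr$ is negative for $N\le1$. Elsewhere it is bounded independently of $\lambda$.

The rescaling $(\hat W,\hat v)\mapsto\vartheta(\hat W,\hat v)(r,Z/\vartheta,t)$ multiplies this quantity by $\vartheta^2$ and preserves the other properties. So we may assume
$$
\partial_t\hat e+\partial_Z\hat J+2\int|\hat s|^2r\,dr\le\delta/4.\tag{5.6}
$$
On a box $r\le c\lambda$, $|Z|\le c\lambda^{1-g}$, $|t|\le c\lambda^2$, both $\rho$ and $\partial_Ze_*$ are constant. There $\hat v=0$ and
$$
\hat W=-\hat Ar^2,\qquad\hat A\asymp\lambda^{-3-g}.\tag{5.7}
$$

**Step 4) Embedding in Poiseuille flow.** We first prepare the background. Take $0\ne v_*\in C_c^\infty(3/4,7/8)$ with $\int v_*r^2=\int v_*r^4=0$. Let $v=\epsilon_1X_1(Z,t)v_*$, where the cutoff $X_1$ equals $1$ on the *plateau* $|Z|,|t|\le1/2$. Put
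$$
W=-r^2+\tfrac14\partial_ZQ|_{r=0}\,r^2\chi_0(4r)+aW_*,
$$
with $a=O(\epsilon_1^2)$ chosen to make $M_3=0$. For small $\epsilon_1$ we have (3.4), (5.3) and $|\sigma-s|\le\delta|s|/4$. In particular, $d:=(\sigma-\nu s)\cdot s$ satisfies $\int_0^1d\,r\,dr\ge2\delta/3$.

On the plateau, the differentials of $M_1,\dots,M_5$ are independent on perturbations supported in $(3/4,7/8)$. Indeed, testing a linear relation where $v_*=0$ eliminates the first four coefficients, and $v_*\ne0$ eliminates the last. Fix five perturbations on which the differential is invertible. By the inverse function theorem, they correct any small defect in the five moments. We call this the *outer correction*.

Now add $(\hat W,\hat v)(r/\epsilon_2,Z/\epsilon_2^2,t/\epsilon_2^2)$. This pair has size $O(\rho^{-1-g})$ and is supported in $r\lesssim\epsilon_2\rho$. Its cross terms with $-r^2$ are $O(\epsilon_2^4\rho^{3-g})$ in $M_3,M_4,e$, and $O(\epsilon_2^4\rho^{2-2g})$ in $J$. The first derivatives of the former, and the $Z$-derivative of the latter, are $O(\epsilon_2^2)$ uniformly in $\lambda$. Use the outer correction to restore $M_1=\dots=M_4=0$ without changing $M_5$. Then (5.3) holds.

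On the image of the box (5.7) we have $W=-(1+\hat A\epsilon_2^{-2})r^2$, $V=0$ and $\sigma=s$. Take a smaller closed box as the patch. Let $r_*(Z,t)\ge0$ be the radius of the slice of $\mathcal P$. From (5.2) and (5.6),
$$
\int_{r_*}^1d\,r\,dr\ge\frac{2\delta}3-\frac\delta4-C\epsilon_2^2>\frac\delta3,\tag{5.8}
$$
for a small $\epsilon_2$ independent of $\lambda$. The factor $2$ in (5.6) accounts for the cross term in $|s|^2$. The remaining parameters may depend on $\lambda$.

Note that
$$
s\cdot(s+2\Omega e_\theta)=W_r^2+s_\theta^2+2\Omega s_\theta\ge W_r^2-\Omega^2 .
$$
Together with (5.4), this gives (3.4) for $r\ge\epsilon_2\rho/2$. In the remaining region $v=0$. Let $\mathcal Z$ be the compact subset of that region where $W_r/r=0$. It misses the patch. Add the swirl
$$
v=\epsilon_3\,\psi_1\,r(1+r^2+8t),
$$
where $\psi_1$ is an axisymmetric cutoff equal to $1$ near $\mathcal Z$ and supported close to it. Restore all five moments by the outer correction.

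Near $\mathcal Z$ we now have $\Omega s_\theta\gtrsim r^2$. Elsewhere on the support of $\psi_1$ we have $W_r^2\gtrsim r^2$ and $\Omega s_\theta=O(\epsilon_3^2r^2)$. So, for small $\epsilon_3$, (3.4) holds for all $r>0$, and (5.3) and (5.8) persist.

Near points of $\mathcal Z$ on the axis, $s_\theta=2\epsilon_3r^2$ and $\sigma_\theta-s_\theta=O(r^4)$. Near the other points of the axis, $|s|\gtrsim r$ and $\sigma_\theta-s_\theta=O(r^2)$. Hence
$$
|s|\gtrsim r^2,\qquad|\sigma-s|\lesssim r|s|\qquad\text{near the axis}.\tag{5.9}
$$

**Step 5) Pointwise positivity.** There is a function $j$, compactly supported in $\mathcal C\setminus\mathcal P$ over the interior of the plateau, such that
$$
d+r^{-1}\partial_rj>0\qquad(r>0).
$$
For fixed $(Z,t)$ this follows from (5.8), since $d>0$ near both ends of $(r_*,1)$. A partition of unity in $(Z,t)$ gives the general case.

Let $\chi$ be a cutoff equal to $1$ on $\operatorname{supp}j$, with the same support restrictions. Put $b_\pm=\chi\pm j/(2r)$ and
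$$
\Phi_1=n^{-5}\frac{s^\perp}{|s|}\Big(b_+\cos(nr+n^9t)+\tfrac12b_-\cos(2nr-2n^9t)\Big),
$$
where $\perp$ denotes rotation in the plane $e_r^\perp$. Adding $\operatorname{div}_y[\Phi]$ to $U$ changes $s$ by
$$
\mathcal L\Phi=\Phi_{rr}+r^{-1}\Phi_r-r^{-2}(4\Phi_\theta e_\theta+\Phi_ze_3).
$$
The nonoscillating part of $\partial_t\Phi_1\cdot\mathcal L\Phi_1$ is
$$
\frac1{2r}\partial_r\big(r(b_+^2-b_-^2)\big)+o(1)=r^{-1}\partial_rj+o(1).
$$
The other terms are $O(n)$, and each oscillates in both $r$ and $t$. Dividing by their time frequencies gives $\Phi_2=O(n^{-8})$, parallel to $s$, such that $\partial_t\Phi_2\cdot s$ cancels them up to $o(1)$. Take $\Phi=\Phi_1+\Phi_2$.

This perturbation preserves $M_1$ and $M_2$. In the other moments, the terms linear in $\Phi$ and the oscillating terms quadratic in $\Phi_1$ are $O(n^{-\infty})$, by integration by parts in $r$. What remains is $O(n^{-8})$, with $Z$-derivative $O(n^{-8})$ and $t$-derivative $O(n^{-2})$. Restore all five moments by the outer correction. Nothing then changes near $\mathcal P$, and
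$$
\sigma_{\rm new}=\sigma+\partial_t\Phi+o(1),\qquad s_{\rm new}=s+\mathcal L\Phi+O(n^{-8}).
$$
The sizes of $\partial_t\Phi_1$, $\partial_t\Phi_2$, $\mathcal L\Phi_1$, $\mathcal L\Phi_2$ are $n^4$, $n$, $n^{-3}$, $n^{-6}$, and $\partial_t\Phi_1\cdot s=o(1)$. Consequently
$$
d_{\rm new}=d+r^{-1}\partial_rj+o(1).
$$
For large $n$, conditions (1) and (3) of Definition 3.3 hold.

**Step 6) The remaining stress.** Take $p_0=\Gamma^2Q-4\Gamma z-\partial_ZW$. The residual of (3.1) with $F=\Gamma[\sigma-s]$ is
$$
f_\theta=-\Gamma^{-1}\partial_Z^2v,\qquad f_z=-2\Gamma^{-1}\partial_Z^2W,
$$
$$
f_r=(\partial_t+V_r\partial_r+W\partial_Z-\Gamma^{-2}\partial_Z^2)V_r-\partial_Z(\sigma_z-W_r).
$$
It is the divergence of the symmetric tensor $G$ with nonzero entries
$$
G_{r\theta}=r^{-2}\int_0^rf_\theta r^2dr,\qquad G_{rz}=2\Gamma^{-1}\partial_ZV_r,\qquad G_{\theta\theta}=r(\partial_zG_{rz}-f_r).
$$
This tensor has compact support because $M_1=M_2=0$, and it vanishes near the patch. At the axis $G_{rz}$ and $G_{\theta\theta}$ are $O(r^3)$. The entry $G_{r\theta}$ is $O(r^2)$ and vanishes near the points of $\mathcal Z$ on the axis. Thus $|G|+|\partial_ZV|\lesssim r|s|$. With (5.9) this gives $|F_0|\lesssim r|E(u_0)|$ near the axis, uniformly for large $\Gamma$, which is condition (2).

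By (5.1) and (5.7), the patch contains a cell of zero drift with $w'\asymp\lambda$ and $\Gamma'/\Gamma\asymp\lambda^{-g}$. This proves (C). ∎

## 6. Proof of Theorem 2.1

**Lemma 6.1.** *Let $\varepsilon>0$ and let $\eta>0$ be small. Starting from any cell with sufficiently large Reynolds number, finitely many applications of Proposition 2.2 produce cells with disjoint closures and a number $r<\eta$, such that every set $S$ meeting all these closures satisfies*
$$
N(S,r)\ge r^{-17/16+C\eta},
$$
*with $C$ absolute. Without changing their number, the final cells can be given arbitrarily large Reynolds numbers and arbitrarily small diameters.*

*Proof.* **Step 1)** We randomize the insertions. Before each one, replace the current cell of type $(w,\Gamma)$ by a coaxial subcell of type $(w/2,\Gamma/8)$. In the moving frame, shift its center by independent uniform amounts in $|t|\le w^2/2$ and $|z|\le\Gamma w/2$. Rotate the inserted flow about the axis by a uniform angle. All choices are independent. For small $\lambda$ the extra constants only replace $\eta$ by $2\eta$.

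Let $n$ be a large multiple of $7$ and put $q=\lambda^n$. Apply to every cell, in this order:

1. (C), repeated $54n+\lceil500\eta n\rceil$ times;
2. (B), repeated $9n$ times;
3. the block of six insertions (C) followed by one (B), repeated $5n/7$ times.

The extra insertions in part 1 keep all Reynolds numbers above $\Gamma_0$. Write $\approx$ and $\lessapprox$ for comparison up to factors $q^{\pm C\eta}$. For large $n$ these absorb powers of $n$ and constants depending on $\lambda$ or the initial cell.

Part 1 ends with one cell, with $w\approx q^{54}$ and $\Gamma\approx q^{-18}$. After $i$ steps of part 2 there are $\approx\lambda^{-7i}$ cells, each of space-time volume
$$
\asymp\Gamma w^5\approx q^{252}\lambda^{7i}.\tag{6.1}
$$
In part 3 we have $\Gamma\approx1$, the width $w$ falls from $\approx q^{63}$ to $\approx q^{68}$, and there are $\approx1/w$ cells of width $w$.

All drift increments are nonpositive. The first branching contributes one of size $\approx q^{-72}$, and all later ones are $\lessapprox q^{-72}$. So after the first branching every drift is negative and of size $\approx q^{-72}$. The final cells have parabolic diameter $\lessapprox q^{-72}(q^{68})^2=q^{64}$. Fix $r\approx q^{64}$ larger than these diameters.

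**Step 2)** Choose two final cells independently and uniformly. We estimate the probability that their centers lie within distance $4r$. They coincide with probability $\approx q^{68}$. Otherwise let $(w,\Gamma)$ be the type of their last common ancestor. The probability that this ancestor belongs to a given generation is at most the reciprocal of the number of cells in that generation. Let $D$ be its child containing the first final cell. The random choices inside $D$ do not move the second final cell.

Suppose first that the ancestor lies in part 2, and that at least five branchings of part 2 remain inside $D$. The $y$-coordinate of the first center then contains five independent summands, uniform on circles of radii comparable to $w$. Their sum has density $O(w^{-2})$, because its Fourier transform is $O((1+w|\xi|)^{-5/2})$. The time shift in $D$ translates the $t$-coordinate and leaves $y$ unchanged. The axial shift translates $z$ and leaves $(y,t)$ unchanged. The conditional probability is therefore
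$$
\lesssim\frac{r^2}{w^2}\cdot\frac{r^2}{w^2}\cdot\frac r{\Gamma w}.
$$
By (6.1), such a generation contributes $\lessapprox r^5q^{-252}\approx q^{68}$.

In every other branching generation, $\Gamma\approx1$ and there are $\approx1/w$ cells. Both centers lie in an ancestor whose drift has constant sign and size $\approx q^{-72}$. So $|z-z'|\le4r$ forces $|t-t'|\lessapprox q^{72}(r+w)$. By the time shift in $D$, this has probability $\lessapprox q^{72}(r+w)/w^2$. The generation contributes
$$
\lessapprox q^{72}(r/w+1)\lessapprox q^{68}.
$$

**Step 3)** There are $O(n)$ generations. So for some outcome of the random choices, the proportion of pairs of centers within distance $4r$ is $\lessapprox q^{68}$. If $N$ balls of radius $r$ cover $S$, the doubled balls cover all the centers. By the Cauchy–Schwarz inequality that proportion is at least $1/N$. Hence $N\ge q^{-68+C\eta}$, and $68/64=17/16$.

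Further insertions (C) in each final cell preserve this conclusion. They keep the drift fixed, while $\Gamma\to\infty$ and $\Gamma w\to0$. ∎

*Proof of Theorem 2.1.* **Step 1) The first cell.** We work on $t\ge-1$ and shift time at the end. The function $W^0=e^{-t}(\cos y_1+\cos y_2)$ and the polynomial $P=2-2t-r^2/2$ solve the heat equation, and $W^0-P=O(r^4+t^2)$. With a cutoff $\chi$ equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, put
$$
W=W^0+\chi(r/\kappa)\big(\chi(t/\kappa^2)(P-W^0)+b(t)r^2\big)+c(t)Y(r/\kappa).
$$
Here $Y\ge0$ is a bump supported in $(1,2)$. Choose $b=O(\kappa^2)$ so that $f=(\partial_t-\Delta)W$ vanishes at $y=0$. Choose $c=O(\kappa^4)$ so that $\int(W-W^0)dy=0$. Then $W=P$ for $r\le\kappa$, $|t|\le\kappa^2$.

The function $f$ is even in $y$, has integral zero, and satisfies $|f|\lesssim r^2$. Integrating along rays near the origin and correcting in an annulus gives $f=\operatorname{div}_yh$, with $|h|\lesssim r^3$ and support in $r\le3\kappa$. Also $h=0$ for $r\le\kappa/2$, $|t|\le\kappa^2$. On the support of $h$ we have $|\nabla W|\gtrsim r$.

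For small $\kappa$ and any $\Lambda>0$, Lemma 4.2 therefore applies to $u=\Lambda We_3$, $p=0$, $F=\Lambda(h\otimes e_3+e_3\otimes h)$. It gives a $C^1$ solution with $|\mu-1|\le\varepsilon$ and initial data of the required form. This solution contains a cell of any prescribed Reynolds number $\Gamma$: take $w$ small and $\Lambda=2\Gamma w^{-3}$.

**Step 2) Iteration.** At stage $k$, apply Lemma 6.1 in every current cell, with viscosity tolerance $2^{-k}\varepsilon$ and with $\eta=\eta_k\to0$. Make the resulting Reynolds numbers large enough for the next stage. If there are $N_k$ new cells in total, make their diameters at most $(2N_k)^{-k}$. Let $(u_k,p_k,\mu_k)$ be the resulting $C^1$ solution, and let $S_k$ be the union of the closures of these cells. The $S_k$ are nested, and $S=\bigcap S_k$ is compact with $\dim_HS=0$.

Each modification takes place where the previous viscosity equals $1$. So $\mu_k$ converges uniformly to a continuous $\mu$, with $|\mu-1|\le\varepsilon$ and $\mu=1$ on $S$. Near any point outside $S$ the sequence $u_k$ is eventually constant. Call its limit $u$.

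**Step 3) Suitability.** We may assume $\varepsilon\le1/2$. By mollification, a $C^1$ solution satisfies the local energy equality. All $u_k$ have the same initial data, so on bounded time intervals they are bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and hence in $L^{10/3}$. Thus $u_k\to u$ strongly in $L^3$ and $\nabla u_k\rightharpoonup\nabla u$ in $L^2$.

Normalize the pressures to have mean zero. They satisfy
$$
-\Delta p_k=\operatorname{div}\operatorname{div}\big(u_k\otimes u_k-\mu_kE(u_k)\big),
$$
so they are bounded in $L^{5/3}$, and a subsequence converges weakly. The equations pass to the limit. The local energy inequality follows by lower semicontinuity.

**Step 4) Dimension.** Every neighborhood of a point of $S$ contains cells from arbitrarily late stages. In such a cell the velocity varies by at least $\Gamma/w$, and this tends to infinity. Later modifications are compactly supported in the cell, so they leave this variation intact near its initial time. Hence $\mathcal S=S$.

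By Lemma 6.1 and $\eta_k\to0$, every nonempty relatively open subset of $S$ has upper box dimension at least $17/16$. By Baire's theorem, any countable cover of $S$ by closed sets has a member containing such a subset. The packing dimension is therefore at least $17/16$ as well (see [4, Chapter 3]). ∎
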